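\documentclass{amsart}
\usepackage[margin=1.15in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{definition}[lem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[lem]{Remark}
\let\om=\omega \let\Om=\Omega \let\f=\frac \let\les=\lesssim
\let\lam=\lambda \let\g=\gamma \let\z=\zeta \let\e=\varepsilon
\newcommand{\cH}{\mathcal H_\gamma}
\newcommand{\cA}{\mathcal A}
\newcommand{\cT}{\mathcal T}
\newcommand{\cE}{\mathcal E}

\title[Stable self-similar blowup and decay]{Stable Self-Similar Blowup and Decay for the Generalized De Gregorio Model on $S^1$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For the generalized Constantin--Lax--Majda model $\om_t+au\om_x=u_x\om$ on a circle, J.~Chen constructed stable self-similar solutions when $|a-1|$ is sufficiently small. We construct such solutions for every $a\ge 7/8$ and prove that they are asymptotically stable under odd perturbations. For $7/8\le a<1$, an open set of smooth odd data blows up with the same profile. For every $a>1$, an open set of smooth odd data decays self-similarly at the rate $t^{-1}$. For $1<a\le3/2$ no smallness is needed: the profile attracts all smooth odd data that are negative on $(0,\pi)$ and have simple zeros. The proofs use no computer assistance.
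\end{abstract}

\maketitle

\section{Introduction}

The generalized Constantin--Lax--Majda (gCLM) model of Okamoto, Sakajo and Wunsch \cite{OSW} is
\begin{equation}\label{eq:DG}
\om_t+au\om_x=u_x\om,\qquad u_x=H\om=\f1{2\pi}P.V.\int_{-\pi}^{\pi}\om(x')\cot\f{x-x'}2\,dx'.
\end{equation}
It is a one-dimensional analogue of the vorticity equation for 3D Euler flow, in which $a$ weighs advection against vortex stretching. The case $a=0$ is due to Constantin, Lax and Majda \cite{CLM}, and the case $a=1$ to De Gregorio \cite{DG}.

Smooth solutions can blow up for $a\le0$ \cite{CLM,CC}. On the real line, stable self-similar blowup is known near $a=0$, near $a=\f12$ and at $a=1$ \cite{EJ,EGM,CHH,Chen20}. Huang, Qin, Wang and Wei \cite{HQWW} found profiles for all $a\le1$, and Huang and Li \cite{HL} proved that these are stable with finite codimension. Hou, Qin and Song \cite{HQS0} found a stable branch near $a=\f32$.

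On a circle, the equilibrium $-\sin x$ of the De Gregorio model is stable, by Jia, Stewart and \v Sver\'ak \cite{JSS} and Lei, Liu and Ren \cite{LLR}. Chen \cite{Chen} perturbed this equilibrium to obtain solutions $\om_a(x)/(1+ct)$ for $|a-1|<\delta$, where $\delta$ is small and not specified, and he proved their asymptotic stability among odd solutions. They blow up if $a<1$ and decay if $a>1$. The computations of Lushnikov, Silantyev and Siegel \cite{LSS} indicate that blowup of this type persists down to $a_c\approx0.689$.

The closest later works are those of Hou, Qin and Song. In \cite{HQS1} they constructed periodic blowup profiles for $0.7342\le a<1$. In \cite{HQS2} they realized these profiles from smooth data by adjusting finitely many initial parameters, which leaves open whether unstable directions exist. They also proved blowup for all $0<a<1$, and global regularity for a class of odd data when $a\ge1$. To our knowledge, stability of periodic profiles on an open set of data, and the existence of decaying periodic profiles, were known only for $a$ close to $1$.

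In this paper we treat the whole half-line $a\ge\f78$.

\subsection{Main results}
All solutions below are odd, and $u(0,t)=0$.

\begin{definition}[Weighted norms]
For $0<\g\le\f12$ and odd, continuous, $2\pi$-periodic $f$, let
\[
\|f\|_{\cH}^2=\int_0^\pi f_x^2\,\rho\,dx,\qquad \rho=\Big(\sin\f x2\Big)^{-2}\Big(\cos\f x2\Big)^{1-2\g}.
\]
\end{definition}

For $\g=\f12$ this is, up to a constant factor, the norm used in \cite{LLR,Chen}. We begin with the profiles.

\begin{thm}\label{thm:profile}
For every $a\ge\f78$, equation \eqref{eq:DG} has a self-similar solution
\[
\om(x,t)=\f{\om_a(x)}{1+(a-1)t}.
\]
The profile $\om_a$ is odd, H\"older continuous on $S^1$, smooth on $(-\pi,\pi)$ and negative on $(0,\pi)$, with $\om_a'(0)<0$ and $H\om_a(0)=1$. Moreover, $\ell=-H\om_a(\pi)$ is positive, and for some $C_a>0$,
\[
\om_a(x)\sim-C_a(\pi-x)^\beta\quad\text{as }x\to\pi^-,\qquad \beta=\f1a\Big(1-\f{a-1}\ell\Big).
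\]
If $a<1$, then $1<\beta\le\f32$. If $a>1$, then $\ell\ge a$ and $a^{-2}\le\beta<a^{-1}$.
\end{thm}

The main result is the stability of these profiles. For a solution with $\om_{0}'(0)<0$, put
\begin{equation}\label{eq:lam}
\lam(t)=\f{\om_a'(0)}{\om_x(0,t)},\qquad\lam_0=\lam(0).
\end{equation}

\begin{thm}\label{thm:stability}
Let $a\ge\f78$, $a\ne1$, and let $0<\g\le\f12$ with $\g<\beta$. There are $\delta,\sigma,C>0$, depending on $a$ and $\g$, with the following property. Suppose that $\om_0\in C^\infty(S^1)$ is odd, $\om_0'(0)<0$, and $\e_0=\|\lam_0\om_0-\om_a\|_{\cH}<\delta$.

(a) If $\f78\le a<1$, the solution blows up at a finite time $T$, $\lam(t)/(T-t)\to1-a$ as $t\to T$, and
\[
\|\lam(t)\om(t)-\om_a\|_{\cH}\le C\e_0\,(\lam(t)/\lam_0)^{\sigma}.
\]

(b) If $a>1$, the solution is global, $\lam(t)/t\to a-1$ as $t\to\infty$, and
\[
\|\lam(t)\om(t)-\om_a\|_{\cH}\le C\e_0\,(\lam(t)/\lam_0)^{-\sigma}.
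\]
In addition, $|\om_x(\pi,t)|\asymp|\om_0'(\pi)|\,(\lam(t)/\lam_0)^{\ell}$.
\end{thm}

\begin{remark}
The hypothesis defines a $C^2$-open set of smooth odd data. This set is nonempty, because cutting off $\om_a$ at distance $r$ from $\pi$ changes it by $O(r^{\beta-\g})$ in $\cH$. The choice $\g=\f12$ is allowed whenever $a<\sqrt2$. Convergence in $\cH$ implies uniform convergence. Thus in (b) we have $\|\om(t)\|_{L^\infty}\asymp t^{-1}$, while $\|\om_x(t)\|_{L^\infty}$ grows at least like $t^a$ if $\om_0'(\pi)\ne0$.
\end{remark}

In part of the range, the smallness assumption can be removed.

\begin{thm}\label{thm:large}
Let $1<a\le\f32$. Let $\om_0\in C^\infty(S^1)$ be odd and negative on $(0,\pi)$, with $\om_0'(0)\ne0$ and $\om_0'(\pi)\ne0$. Then $\lam(t)/t\to a-1$ as $t\to\infty$, and
\[
\int_0^\pi|\lam(t)\om(x,t)-\om_a(x)|\cot\f x2\,dx\le C(a,\om_0)(1+t)^{-a/2}.
\]
\end{thm}

Theorem \ref{thm:stability}(b) covers all $a>1$. On the blowup side we do not reach the conjectured endpoint $a_c$; see Section \ref{sec:open}.

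\subsection{The main ideas and the outline of the proofs}
Away from $a=1$ there is no accurate explicit approximation of $\om_a$. We therefore look for a stability estimate that needs very little information about the profile.

1. We construct $\om_a$ by a fixed-point argument for its logarithmic derivative, which yields two-sided pointwise bounds. The use of monotonicity properties of the Biot--Savart law in such an argument comes from \cite{HQWW,HQS1}.

2. We estimate the perturbation in $L^2$ with a singular weight. As in \cite{CHH,LLR,Chen}, the weight produces damping from the transport term and cancels the Hilbert transform term. The remaining nonlocal term is not small. We control it in Lemma \ref{lem:key} by an exact identity and the classical Schur test. Stability then reduces to a pointwise quadratic inequality.

3. The positive function in the Schur test is arbitrary. Taking it to be the solution itself gives a Lyapunov functional for large data. This functional combines a weighted moment of $\om$, of the kind used in \cite{ChenDG}, with a moment of $|\om|^{-a}$, of the kind used in \cite{HQS2}.

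\medskip
\noindent\textbf{Organization of the paper.}
Theorems \ref{thm:profile}, \ref{thm:stability} and \ref{thm:large} are proved in Sections \ref{sec:profile}, \ref{sec:stab} and \ref{sec:large}. Section \ref{sec:open} describes what remains open. The Appendix contains two elementary inequalities.

\medskip
\noindent\textbf{Notations.}
Integrals without limits are over $(0,\pi)$. Constants in $\les$ and $\asymp$ may depend on $a$ and $\g$. We write
\[
p=\f1a,\qquad \z=\sin^2\f x2,\qquad y=\tan\f x2,\qquad D=\sin x\,\partial_x=y\,\partial_y .
\]
Let $\Lambda=H\partial_x$, so that $\Lambda\sin kx=k\sin kx$. For odd $f$ we have $(\Lambda^{-1}f)_x=-Hf$, $-Hf(0)=\f1\pi\int f\cot\f x2$, and
\begin{equation}\label{eq:green}
\Lambda^{-1}f(x)=\f1\pi\int L\Big(\f y{y'}\Big)f(x')\,dx',\qquad L(s)=\log\Big|\f{1+s}{1-s}\Big|,\qquad y'=\tan\f{x'}2 .
\end{equation}
Here $L(s)=L(1/s)=2\sum_{j\ge0}s^{2j+1}/(2j+1)$ for $0<s<1$. In particular, the kernel is positive and symmetric.

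\section{Construction of the self-similar profiles}\label{sec:profile}

\subsection{Dynamic rescaling formulation}
For a smooth odd solution,
\begin{equation}\label{eq:slope}
\partial_t\om_x=(1-a)u_x\om_x\qquad\text{at }x=0\text{ and at }x=\pi .
\end{equation}
With $\lam$ as in \eqref{eq:lam}, define
\[
\Om=-\lam\om,\qquad V=\lam u=\Lambda^{-1}\Om,\qquad \tau=a\int_0^t\lam^{-1}\,dt'.
\]
Then $\Om_x(0,\tau)$ is constant, and
\begin{equation}\label{eq:dyn}
\Om_\tau+V\Om_x=\big(pV_x+(1-p)V_x(0)\big)\Om ,
\end{equation}
\begin{equation}\label{eq:lamode}
\f{d\lam}{dt}=(a-1)V_x(0),\qquad \f{d\log\lam}{d\tau}=(1-p)V_x(0).
\end{equation}
The function $\om_a=-F$ gives a self-similar solution as in Theorem \ref{thm:profile} if
\begin{equation}\label{eq:prof}
vF'=(pv'+1-p)F,\qquad v=\Lambda^{-1}F,\qquad v'(0)=1 .
\end{equation}

\subsection{The fixed-point map}
Given a measurable function $B:(0,\pi)\to[\f13,4]$, let $F$ be the odd function with
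\[
F=c_B\,y\exp\Big(-\f12\int_0^xB(x')y'\,dx'\Big)\quad\text{on }(0,\pi).
\]
The constant $c_B>0$ is chosen so that $v=\Lambda^{-1}F$ satisfies $v'(0)=1$. Then $F$ is locally Lipschitz on $(-\pi,\pi)$, and $F\les(\pi-x)^{-2/3}$ uniformly in $B$. Hence $v\in C^1(-\pi,\pi)\cap W^{1,4/3}(S^1)$ and $v>0$ on $(0,\pi)$. We have $DF/F=1-\z B$, and we define $w,X,J$ by
\begin{equation}\label{eq:XJ}
w=\f v{\sin x},\qquad \f{Dv}v=1-\z X,\qquad \f1w=1-\z J .
\end{equation}
Note that $Dw=\z(2-X)w$. Dividing \eqref{eq:prof} by $wF$, we see that it is equivalent to
\begin{equation}\label{eq:fix}
B=\cT B,\qquad\text{where}\quad \cT B=pX+(1-p)J .
\end{equation}

Observe that $(F\cot\f x2)'=-\f12BF$. The addition formula for the cotangent gives
\[
H\big(F\cot\tfrac x2\big)=\cot\tfrac x2\,(HF-HF(0))=\cot\tfrac x2\,(1-v').
\]
Since $\Lambda^{-1}\partial_x=-H$, we get $\Lambda^{-1}(BF)=2\cot\f x2\,(1-v')$. Equivalently,
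\begin{equation}\label{eq:Q}
1-v'=\z wQ,\qquad Dw+\big(1+(Q-2)\z\big)w=1,\qquad\text{where}\quad Q=\f{\Lambda^{-1}(BF)}{\Lambda^{-1}F}.
\end{equation}
By \eqref{eq:green}, $\inf B\le Q\le\sup B$.

A subscript $b$ will indicate that $B$ is the constant $b$. In this case $Q=b$. The equation for $w$ in \eqref{eq:Q} has only one solution bounded at $0$, and $D\z=2\z(1-\z)$. Therefore
\begin{equation}\label{eq:series}
w_b=\sum_{n\ge0}c_n\z^n,\qquad c_0=1,\quad c_n=\f{2n-b}{2n+1}c_{n-1},\qquad X_b=b+J_b .
\end{equation}
For $b>1$ we have $nc_n\to0$, and summing the recursion gives $w_b(\pi)=1/(b-1)$.

For $b\le2$, the factors in the recursion lie in $[\f{2-b}3,1]$. Thus $w_b$ is nondecreasing and $\f{2-b}3\z w_b\le w_b-1\le\z w_b$. It follows that
\begin{equation}\label{eq:small}
\f{2-b}3\le J_b\le1,\qquad \f23(1+b)\le X_b\le2\qquad(b\le2).
\end{equation}

For $b=\f72$, all $c_n$ with $n\ge1$ are negative, $c_1=-\f12$, and $w_b(\pi)=\f25$. Hence $1-\f35\z\le w_b\le1-\f12\z$ and
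\begin{equation}\label{eq:big}
-\tfrac32\le J_{7/2}\le-\tfrac12,\qquad X_{7/2}\ge2 .
\end{equation}
We also have
\begin{equation}\label{eq:45}
\z X_{7/2}<2\qquad\text{for }\z\le\tfrac45 .
\end{equation}
Indeed, \eqref{eq:45} says that $(\f72\z-1)w_{7/2}<1$, which is clear for $\z\le\f27$. On $[\f27,\f45]$ the left side is at most
\[
\Big(\f72\z-1\Big)\Big(1-\f\z2-\f{\z^2}{20}-\f{\z^3}{56}-\f{\z^4}{112}\Big).
\]
This polynomial has derivative at least $3.5\cdot0.55-1.8\cdot0.64>0$ there. Its value at $\f45$ is $1.8\cdot0.5552<1$.

\begin{lem}\label{lem:comp}
Let $\f13\le b_1\le B\le b_2\le4$.

(a) $w_{b_2}\le w\le w_{b_1}$, that is, $J_{b_2}\le J\le J_{b_1}$.

(b) On any open interval where $0\le\z X_{b_2}\le2$, we have $X\le X_{b_2}$. On any open interval where $0\le\z X_{b_1}\le2$, we have $X\ge X_{b_1}$.

(c) $\z X\le\f73$ on $(0,\pi)$.
\end{lem}

\begin{proof}
(a) By \eqref{eq:Q}, $h=w-w_{b_2}$ satisfies $Dh+(1+(b_2-2)\z)h\ge0$. The integrating factor vanishes at $x=0$, where $h$ is bounded. So $h\ge0$. The other bound is proved in the same way.

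(b) Fix $x_0$ and write $v_b=v^-+v^+$, where $v^-$ and $v^+$ are obtained by applying \eqref{eq:green} to $F_b\mathbf 1_{(0,x_0)}$ and $F_b\mathbf 1_{(x_0,\pi)}$. The series for $L$ shows that $Dv^+\ge v^+$ for $x<x_0$, and that $Dv^-\le-v^-$ for $x>x_0$. On an interval where $k=Dv_b/v_b\in[-1,1]$, we therefore have, for $x\ne x_0$,
\[
Dv^+-kv^+=-(Dv^--kv^-)\ge0 .
\]
On this interval the continuous function $v^+/v_b$ is nondecreasing and $v^-/v_b$ is nonincreasing.

Since $F/F_{b_2}$ is nondecreasing, $F$ is a positive superposition of the functions $F_{b_2}\mathbf 1_{(x_0,\pi)}$. So $v/v_{b_2}$ is nondecreasing on the interval in question, which means $X\le X_{b_2}$. Likewise $F$ is a positive superposition of the functions $F_{b_1}\mathbf 1_{(0,x_0)}$, which gives the second claim.

(c) The function $y^4F\sin x$ is nondecreasing, since its logarithmic $D$-derivative is $6-(B+2)\z$. So $F\sin x$ is a positive superposition of the functions $y^{-4}\mathbf 1_{y>y_0}$. As $dx'=\sin x'\,dy'/y'$, each of them contributes $\pi^{-1}y^{-4}\int_0^{y/y_0}s^3L(s)\,ds$ to $v$. By Lemma \ref{lem:L}, $y^{4/3}v$ is nondecreasing, which is the claim.
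\end{proof}

\subsection{Existence of a fixed point}
We find $b_1,b_2$ such that $\cT$ preserves the set $\mathcal K=\{B:\ b_1\le B\le b_2\}$.

\emph{Case $p\le1$.} Take $b_1=\f{1+p^2}{3-2p}$ and $b_2=1+p$, so that $\f13\le b_1\le b_2\le2$. Lemma \ref{lem:comp} and \eqref{eq:small} give
\begin{equation}\label{eq:bd1}
\tfrac89\le\tfrac23(1+b_1)\le X\le2,\qquad \tfrac13(1-p)\le J\le1 .
\end{equation}
Hence $b_1=\f23p(1+b_1)+\f13(1-p)^2\le\cT B\le2p+1-p=b_2$.

\emph{Case $1<p\le\f87$.} Take $b_1=2$ and $b_2=\f72$. Since $w_2=1$ and $X_2=2$, Lemma \ref{lem:comp} and \eqref{eq:big} give
\begin{equation}\label{eq:bd2}
X\ge2,\qquad -\tfrac32\le J_{7/2}\le J\le0,\qquad 2\le\cT B\le\tfrac87X-\tfrac17J_{7/2}.
\end{equation}
Where $\z X_{7/2}<2$, Lemma \ref{lem:comp}(b) gives $X\le\f72+J_{7/2}$, and so $\cT B\le4+J_{7/2}\le\f72$. At all other points we have $-\z J_{7/2}\le\f72\z-2$, and $\z>\f45$ by \eqref{eq:45}. There Lemma \ref{lem:comp}(c) gives
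\[
\z\,\cT B\le\f83+\f17\Big(\f72\z-2\Big)=\f{50}{21}+\f\z2<\f72\z .
\]

The set $\mathcal K$ is convex, and it is compact and metrizable in the weak-$*$ topology of $L^\infty$. If $B_n\to B$ in this topology, then $F_n\to F$ in $L^{4/3}$ by dominated convergence, so $v_n\to v$ uniformly. Since
\[
\z\,\cT B=1-pD\log v-(1-p)\f{\sin x}v,
\]
the bounded sequence $\cT B_n$ converges to $\cT B$ in distributions, hence weak-$*$. The Schauder--Tychonoff theorem gives a fixed point. From now on $B,F,v,w,X,J$ refer to this fixed point, and $\om_a=-F$.

\subsection{Regularity of the profile}
By \eqref{eq:prof},
\[
F'=\f Fv\,(pv'+1-p),\qquad \Big(\log\f Fv\Big)'=(1-p)\f{1-v'}v .
\]
Suppose that $F\in C^{k,\kappa}_{loc}(-\pi,\pi)$ with $0<\kappa<1$. Then $v\in C^{k+1,\kappa}_{loc}$. The second identity gives $F/v\in C^{k,\kappa}_{loc}$; for $k=0$ we use that $(1-v')/v=yQ/2$ is locally bounded. The first identity then gives $F\in C^{k+1,\kappa}_{loc}$. Thus $F$ is smooth on $(-\pi,\pi)$.

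Since $X-2$ does not change sign, $w$ is monotone. Let $\ell\in(0,\infty]$ be its limit at $\pi$. By Lemma \ref{lem:comp}(a),
\begin{equation}\label{eq:w}
\tfrac25\le w\le1\quad\text{if }a\le1,\qquad\qquad w\ge1\ \text{ and }\ \ell\ge w_{1+p}(\pi)=a\quad\text{if }a>1 .
\end{equation}
Put $r=\pi-x$. Integrating \eqref{eq:prof} gives
\begin{equation}\label{eq:Fv}
F=Cv^p\exp\Big((1-p)\int_{\pi/2}^x\f{dx'}{w\sin x'}\Big).
\end{equation}
If $\ell<\infty$, then $F=r^{\beta+o(1)}$ with $\beta=p-(1-p)/\ell>0$. If $\ell=\infty$, then $F\le r^{p/4+o(1)}$, because $v\in C^{1/4}$ and $v(\pi)=0$. Since $|F'|\les F/r$ near $\pi$, in both cases $F\in C^\kappa(S^1)$ for some $\kappa\in(0,1)$. Hence $v\in C^{1,\kappa}(S^1)$, $\ell=-v'(\pi)$ is finite, and $w=\ell+O(r^\kappa)$. Now \eqref{eq:Fv} gives $F\sim C_ar^\beta$, and the bounds on $\beta$ follow from \eqref{eq:w}. This proves Theorem \ref{thm:profile}.

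We record one consequence. The Hilbert transform is bounded on $L^2(S^1)$ with the weight $|\sin\f x2|^{s_1}|\cos\f x2|^{s_2}$ whenever $|s_1|,|s_2|<1$ \cite{HMW}. We have $v''=-HF'$ and $vF''=(1-p)(1-v')F'+pv''F$, and $v''$ is smooth and odd near $0$. Therefore, for $\g<\beta$,
\begin{equation}\label{eq:reg}
F'\sin\tfrac x2,\quad v'',\quad F''\sin x\ \in L^2(\rho).
\end{equation}

\section{Stability of the self-similar profiles}\label{sec:stab}

Let $\Om$ come from a smooth solution, and put
\[
f=\Om-F,\qquad \psi=\Lambda^{-1}f=V-v,\qquad M=\psi'(0).
\]
By \eqref{eq:lam}, $f=O(x^3)$ at the origin. From \eqref{eq:dyn} and \eqref{eq:prof},
\begin{equation}\label{eq:f}
f_\tau+Vf_x=\big(pV_x+(1-p)V_x(0)\big)f+F\cA f,\qquad \cA f=p\psi'+(1-p)M-\f{F'}F\psi .
\end{equation}
We will use
\[
W=\f{2\sin x}{(1-\cos x)^2}=\f1\z\cot\f x2,\qquad g=\f f{1-\cos x},\qquad \|f\|_Y^2=\int\f{f^2W}F=2\int\f{\sin x}Fg^2 .
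\]
Note that $DW/W=2\z-3$.

\subsection{The nonlocal term}

\begin{lem}\label{lem:key}
Let $\Phi$ be bounded and positive on $(0,\pi)$, and let $\nu>0$ and $\nu_0<\nu$. If $g\in L^2$, then
\[
\int fW\cA f\le\int K\,\f{\Lambda^{-1}\Phi}{\Phi}\,g^2,\qquad K=\f{(B\z-1+\nu)^2}{2\nu}+\f{(B-\nu_0)^2}{8(\nu-\nu_0)} .
\]
\end{lem}

\begin{proof}
We have $M=\f1\pi\int g\sin x$. Define $\mu$ by $\psi=M\sin x+(1-\cos x)\mu$. For $h=\sum h_k\sin kx$, write $\tilde h=\sum h_k\cos kx$.

First let $g$ be a sine polynomial. Then $\psi-M\sin x$ is a sine polynomial vanishing to third order at $0$, so $\mu$ is also a sine polynomial. The real part of the identity $(1-\cos x)\sum g_ke^{ikx}=-\f12g_1+\sum f_ke^{ikx}$ gives
\begin{equation}\label{eq:gmu}
\psi'-M=(1-\cos x)\tilde g,\qquad\text{hence}\qquad \mu'+\mu\cot\f x2=\tilde g+M .
\end{equation}
The function $2g\tilde g=\sum_{j,k\ge1}g_jg_k\sin(j+k)x$ is orthogonal to $\sin x$. Therefore
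\[
\int fW(\psi'-M)=2\int g\tilde g\sin x=0 .
\]
Since $F'/F=(1-B\z)/\sin x$, we obtain
\begin{equation}\label{eq:id1}
\int fW\cA f=M\int Bg\sin x+2\int(B\z-1)g\mu .
\end{equation}
Next, $\int\sin kx\cot\f x2=\pi$ for all $k\ge1$. Integrating the second identity in \eqref{eq:gmu} gives $\sum\mu_k=M$, and thus $\int\mu\tilde\mu\cot\f x2=\f\pi2M^2$. Multiplying the same identity by $\tilde\mu$ and integrating gives
\begin{equation}\label{eq:id2}
\int g\mu=\int\tilde g\tilde\mu=\int\mu\Lambda\mu+\f\pi2M^2 .
\end{equation}
In particular, $g\mapsto\mu$ is bounded from $L^2$ to $H^{1/2}$. So \eqref{eq:id1} and \eqref{eq:id2} extend to all $g\in L^2$.

Combining the two identities, we find
\[
\int fW\cA f=\Big[2\int(B\z-1+\nu)g\mu-2\nu\int\mu\Lambda\mu\Big]+\Big[M\int(B-\nu_0)g\sin x-(\nu-\nu_0)\pi M^2\Big].
\]
Let $q=\Lambda^{-1}\Phi/\Phi$. By Lemma \ref{lem:schur}, $\int\mu\Lambda\mu\ge\int\mu^2/q$ and $\int\sin^2x/q\le\f\pi2$. Completing the square pointwise in $\mu$ bounds the first bracket by $\f1{2\nu}\int(B\z-1+\nu)^2qg^2$. Completing the square in $M$ and using the Cauchy--Schwarz inequality bounds the second bracket by
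\[
\f{\big(\int(B-\nu_0)g\sin x\big)^2}{4\pi(\nu-\nu_0)}\le\f1{8(\nu-\nu_0)}\int(B-\nu_0)^2qg^2 .\qedhere
\]
\end{proof}

\subsection{Weighted $L^2$ estimates}
Let $d=1+\z(B+X-2)$, so that $D\log(vFW)=-d$.

\begin{lem}\label{lem:point}
Choose $(\nu,\nu_0)=(1,0)$ if $a\ge1$, and $(\nu,\nu_0)=(3,\f52)$ if $\f78\le a<1$. Then $K\le d-\f1{12}$ on $(0,\pi)$.
\end{lem}

\begin{proof}
For fixed values of $B$ and $X$, the expression $K-d$ is convex in $\z$. So it suffices to check $\z=0$ and $\z=1$. At $\z=1$ the claim reads $P(B)\le X-\f1{12}$, where $P(B)=K|_{\z=1}+1-B$ is convex.

Let $a\ge1$. Then $\f13\le B\le2$ and $K=\f12B^2\z^2+\f18B^2$. At $\z=0$ we have $K\le\f12$. Moreover, $P(B)=\f58B^2-B+1$. If $B\le1$, then $P(B)\le\f34$, while $X\ge\f89$ by \eqref{eq:bd1}. If $B>1$, then $X\ge B$, because $B$ is a convex combination of $X$ and $J\le1$. In this case $P(B)\le B-\f38\le X-\f38$.

Let $\f78\le a<1$. Then $2\le B\le\f72$ and $K=\f16(B\z+2)^2+\f14(B-\f52)^2$. At $\z=0$ we have $K\le\f{11}{12}$. By \eqref{eq:bd2},
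\[
X\ge\max\big(2,\tfrac78B-\tfrac3{16}\big).
\]
At $B=2,\f52,\f72$, this lower bound equals $2,2,\f{69}{24}$, and $P$ equals $\f{83}{48},\f{15}8,\f{67}{24}$. The lower bound is affine between these points and $P$ is convex, so the claim follows.
\end{proof}

We write $\|f\|=\|f\|_{\cH}$ and $N=\|f\|_{L^\infty}+\|\psi'\|_{L^\infty}$. The Cauchy--Schwarz inequality, Hardy's inequality at $0$, the bound $\beta\le\f32$, and the weighted bound for $H$ give
\begin{equation}\label{eq:basic}
\|f\|_{C^\g}+\Big\|\f f{\sin\f x2}\Big\|_{L^\infty}+\|f\|_Y\les\|f\|,\qquad \int(\psi'')^2\Big(\sin\f x2\Big)^{3/2}\rho\les\|f\|^2 .
\end{equation}
We have $N\les\|f\|_{C^{\g/2}}$, and the embedding $C^\g\subset C^{\g/2}$ is compact. Hence, for every $\e>0$,
\begin{equation}\label{eq:interp}
N\le\e\|f\|+C_\e\|f\|_Y .
\end{equation}
Also $|\psi|\les N\sin x$, since $\psi(0)=\psi(\pi)=0$.

Multiply \eqref{eq:f} by $fW/F$ and integrate by parts. There are no boundary terms, because $f=O(x^3)$ at $0$ and $\beta<2$. The local terms give $f^2W/F$ times
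\[
\f12\Big(V_x+V\f{W'}W-V\f{F'}F\Big)+pV_x+(1-p)V_x(0)=-\f12wd+O(N),
\]
where we used \eqref{eq:prof}. Note that $\f12wf^2W/F=vg^2/F$. Lemma \ref{lem:key} with $\Phi=F$, Lemma \ref{lem:point} and \eqref{eq:w} now yield
\begin{equation}\label{eq:L2}
\f12\f d{d\tau}\|f\|_Y^2\le\int(K-d)\f vFg^2+CN\|f\|_Y^2\le-\f1{60}\|f\|_Y^2+C\|f\|^3 .
\end{equation}

\subsection{Weighted $H^1$ estimates}
Differentiating \eqref{eq:f} gives
\begin{gather*}
f_{x\tau}+Vf_{xx}=(1-p)(V_x(0)-V_x)f_x+pF\psi''+pf\psi''+R,\\
R=pv''f+(1-p)(M-\psi')F'-\psi F'' .
\end{gather*}
We multiply by $f_x\varphi$, where $\varphi=\rho e^{-A\z}$ and $A>0$ is chosen below. The integration by parts is justified by \eqref{eq:reg}, together with $f_x=O(x^2)$ at $0$ and $|f_x|\les1+(\pi-x)^{\beta-1}$ at $\pi$.

\emph{Local terms.} They give $\int(m+O(N))f_x^2\varphi$, where
\[
m=\f{v'}2+(1-p)(1-v')-\f w2\Big(2(1-\z)+(1-2\g)\z+2A\z(1-\z)\Big).
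\]
The function $m$ is continuous on $[0,\pi]$, with $m(0)=-\f12$ and $m(\pi)=\ell(\g-\beta)<0$. We fix $A$ so large that $\max m<0$.

\emph{The term $R$.} By \eqref{eq:basic}, $|\psi'-M|\les x^{3/4}\|f\|$ near $0$. We use this on $(0,r)$, and $|\psi'-M|\le2N$ elsewhere. With \eqref{eq:reg}, we get for small $r>0$
\[
\|R\|_{L^2(\rho)}\le Cr^{1/4}\|f\|+C_rN .
\]

\emph{The term $F\psi''$.} By \eqref{eq:basic}, the integral of $|F\varphi f_x\psi''|$ over $(0,r)\cup(\pi-r,\pi)$ is at most $C(r^{1/4}+r^\beta)\|f\|^2$. Let $h$ be the odd extension of $F\varphi$ times a smooth cutoff that is supported in $(0,\pi)$ and equals $1$ on $[r,\pi-r]$. Since $\psi''=-Hf_x$,
\[
\int hf_x\psi''=-\f1{8\pi}\iint_{S^1\times S^1}(h(x)-h(x'))\cot\f{x-x'}2\,f_x(x)f_x(x')\,dx\,dx' .
\]
The kernel is smooth. Integrating by parts in both variables bounds this by $C_rN^2$.

\emph{The term $f\psi''$.} By \eqref{eq:basic}, $\|f\psi''\|_{L^2(\rho)}\les\|f\|^2$.

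We choose $r$ small and then apply \eqref{eq:interp}. For some $c>0$ this gives
\begin{equation}\label{eq:H1}
\f12\f d{d\tau}\int f_x^2\varphi\le-c\|f\|^2+C\|f\|_Y^2+C\|f\|^3 .
\end{equation}

\subsection{Nonlinear stability and rescaling}
Let $E=\int f_x^2\varphi+A_1\|f\|_Y^2$, so that $E\asymp\|f\|^2$. If $A_1$ is large, \eqref{eq:L2} and \eqref{eq:H1} give $E'\le-4c_1E+CE^{3/2}$ for some $c_1>0$. Hence, if $\delta$ is small,
\begin{equation}\label{eq:decay}
N(\tau)\les\|f(\tau)\|\les\e_0e^{-c_1\tau}
\end{equation}
on the maximal interval of existence $[0,T)$. By \eqref{eq:lamode} and $V_x(0)=1+M$,
\begin{equation}\label{eq:lamtau}
\lam\asymp\lam_0e^{(1-p)\tau}.
\end{equation}

A smooth solution of \eqref{eq:DG} continues past a finite time $T$ if
\[
\int_0^T\big(\|\om\|_{L^\infty}+\|H\om\|_{L^\infty}\big)dt<\infty;
\]
see \cite{OSW} or \cite[Section 3]{HQS2}. Suppose that $\tau$ stays bounded on $[0,T)$. Since $dt=p\lam\,d\tau$, both $T$ and this integral are then finite, which is a contradiction. So $\tau\to\infty$ as $t\to T$, and $\lam'(t)\to a-1$.

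If $a<1$, \eqref{eq:lamtau} shows that $\lam\to0$ and $T=p\int_0^\infty\lam\,d\tau<\infty$. Thus $\lam(t)/(T-t)\to1-a$. If $a>1$, then $T=\infty$ and $\lam(t)/t\to a-1$. In both cases the convergence estimate follows from \eqref{eq:decay} and \eqref{eq:lamtau}, with $\sigma=c_1/|1-p|$. Finally, \eqref{eq:slope} gives
\[
\partial_\tau\om_x(\pi)=(1-p)(\ell-\psi'(\pi))\,\om_x(\pi),
\]
and $\psi'(\pi)$ is integrable in $\tau$. This gives the last claim in (b) and completes the proof of Theorem \ref{thm:stability}.

\section{Proof of Theorem \ref{thm:large}}\label{sec:large}

By \cite[Theorem 1.4]{HQS2}, for $a\ge1$ every smooth odd datum that is negative on $(0,\pi)$ has a global smooth solution. The sign is preserved along characteristics, and the zeros at $0$ and $\pi$ remain simple by \eqref{eq:slope}. Put $\theta=\Om/F>0$ and
\[
\cE=\int\eta(\theta)FW,\qquad \eta(\theta)=p\,\theta^{-a}+\theta-1-p .
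\]
Locally uniformly in time, $\theta=1+O(x^2)$ at $0$, and $\eta(\theta)FW=O((\pi-x)^{1-a})$ at $\pi$. Since $a<2$, $\cE$ is finite, and the integration by parts below has no boundary terms. By Bernoulli's inequality, $\eta(\theta)\ge(\theta-1)^2/\theta$, that is,
\begin{equation}\label{eq:eta}
\eta(\theta)F\ge f^2/\Om .
\end{equation}

Equations \eqref{eq:dyn} and \eqref{eq:prof} give
\[
\theta_\tau+V\theta_x=\theta\,\cA f,\qquad \cA f=pV_x+(1-p)V_x(0)-VF'/F .
\]
The function $\eta$ satisfies $\theta\eta'(\theta)=(1+a)(\theta-1)-a\eta(\theta)$. Hence
\[
\f{d\cE}{d\tau}=\int\eta(\theta)\big[(VFW)_x-aFW\cA f\big]+(1+a)\int fW\cA f .
\]
The terms containing $V_x(x)$ cancel in the bracket. We are left with
\begin{equation}\label{eq:ent}
\f{d\cE}{d\tau}+(a-1)V_x(0)\cE=(1+a)\Big[\int fW\cA f-\int S\,\eta(\theta)FW\f V{\sin x}\Big],
\end{equation}
where $S=\f{3-2\z}{1+a}+B\z-1$.

We claim that $K\le2S$ for $(\nu,\nu_0)=(1,0)$. This is equivalent to
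\[
(2-B\z)^2+\f{B^2}4\le\f{4p\,(3-2\z)}{1+p},
\]
and by convexity we only need to check $\z=0$ and $\z=1$. Since $\f23\le p<1$, we have $\f45<b_1\le B\le1+p$.

At $\z=0$ it suffices to show $4+\f14(1+p)^2\le\f{12p}{1+p}$. This holds at $p=\f23$ and $p=1$, and so it holds in between by convexity. At $\z=1$, the left side is at most $\f85$ for $B\in[\f45,2]$, and the right side is at least $\f85$. This proves the claim.

In particular $S\ge0$. By \eqref{eq:eta} and Lemma \ref{lem:key}, now applied with $\Phi=\Om$,
\[
\int S\,\eta(\theta)FW\f V{\sin x}\ge\int2S\,\f V\Om\,g^2\ge\int fW\cA f .
\]
So the right side of \eqref{eq:ent} is nonpositive. By \eqref{eq:lamode}, $\lam^a\cE$ is nonincreasing. Since $V_x(0)>0$, $\lam$ is increasing, and
\begin{equation}\label{eq:Edecay}
\cE\le\cE(0)(\lam_0/\lam)^a\le\cE(0).
\end{equation}
The Cauchy--Schwarz inequality, \eqref{eq:eta} and $\cot\f x2\le W$ give
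\begin{equation}\label{eq:CS}
\pi^2(V_x(0)-1)^2\le\Big(\int|f|\cot\f x2\Big)^2\le\int\Om\cot\f x2\int\f{f^2}\Om\cot\f x2\le\pi V_x(0)\,\cE .
\end{equation}
Thus $V_x(0)$ stays in a compact subset of $(0,\infty)$. By \eqref{eq:lamode}, $\lam(t)$ is comparable to $1+t$, with constants depending on $\om_0$. Now \eqref{eq:Edecay} and \eqref{eq:CS} give the stated bound on $\int|f|\cot\f x2$. They also give $V_x(0)\to1$, so $\lam(t)/t\to a-1$. This proves Theorem \ref{thm:large}.

\section{The remaining range of parameters}\label{sec:open}

We have not proved stability for $a_c<a<\f78$. The computations in \cite{LSS} indicate that the profile concentrates as $a$ decreases to $a_c$, so that $B$ becomes large. At $x=0$ we have $K\ge\f B2-1+\f1{2\nu}$ and $d=1$. Hence no choice of $\nu,\nu_0$ gives $K<d$ once $B(0)\ge4$.

We also do not know whether Theorem \ref{thm:large} holds for all $a>1$. The coefficient $S$ in \eqref{eq:ent} is negative at the origin when $a>2$, so that range requires a different argument. Perturbations that are not odd are not treated here. Nor is uniqueness: for $a<1$ we do not claim that $\om_a$ coincides with the profiles in \cite{Chen,HQS1}.

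\appendix
\section{}

The first lemma is the Schur test, written as a Picone-type inequality.

\begin{lem}\label{lem:schur}
Let $\Phi$ be bounded and positive on $(0,\pi)$, and let $U=\Lambda^{-1}\Phi$. For every odd $\mu\in H^{1/2}(S^1)$,
\[
\int\f\Phi U\mu^2\le\int\mu\Lambda\mu .
\]
\end{lem}

\begin{proof}
By Fatou's lemma we may assume that $\mu$ is a sine polynomial. Since $L(y/y')\ge\f12\sin x\sin x'$, we have $U\ge c\sin x$ for some $c>0$. So $h=\Phi\mu/U$ is bounded. The kernel in \eqref{eq:green} is positive and symmetric, and
\[
2h(x)h(x')\le h(x)^2\f{\Phi(x')}{\Phi(x)}+h(x')^2\f{\Phi(x)}{\Phi(x')} .
\]
Hence $\int h\Lambda^{-1}h\le\int h^2U/\Phi=\int h\mu$. By the Cauchy--Schwarz inequality,
\[
\Big(\int h\mu\Big)^2\le\int h\Lambda^{-1}h\int\mu\Lambda\mu\le\int h\mu\int\mu\Lambda\mu .\qedhere
\]
\end{proof}

\begin{lem}\label{lem:L}
Let $I(s)=\int_0^sr^3L(r)\,dr$. Then $s^{-8/3}I(s)$ is nondecreasing on $(0,\infty)$.
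\end{lem}

\begin{proof}
We must show that $3s^4L(s)\ge8I(s)$ for $s\ne1$. For $s<1$, $L$ is increasing, so $4I\le s^4L$. For $s>1$ we use
\[
I=\f{s^4-1}4L+\f s2+\f{s^3}6,\qquad L\ge\f2s+\f2{3s^3}+\f2{5s^5}.
\]
These give
\[
3s^4L-8I=(s^4+2)L-4s-\f43s^3\ge\f1s\Big(\f23s^4-\f{10}3s^2+\f{22}5\Big).
\]
The last expression is positive, because the quadratic in $s^2$ has negative discriminant.
\end{proof}

\end{document}
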